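\documentclass[a4paper,11pt]{article}
\usepackage[english]{babel}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\B}{\mathbb B}
\newcommand{\Lk}{\mathcal L_k}
\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dimH}{\dim_{\mathcal H}}
\providecommand{\abs}[1]{\lvert#1\rvert}
\providecommand{\norm}[1]{\lVert#1\rVert}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{nota}{Remark}[section]
\numberwithin{equation}{section}

\title{Non-splat singularity for the one-phase Muskat problem in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

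\begin{abstract}
C\'ordoba and Pernas-Casta\~no \cite{nonsplat} proved that a smooth planar interface between a fluid and a dry region in a porous medium cannot collapse along an arc. We show that in every dimension $n\ge2$ and at every positive time, also after the first singularity, the interface is real-analytic outside a set of Hausdorff dimension at most $n-2$. This bound is sharp. The main step is a dichotomy for the singular set of the obstacle problem, which in the plane is due to Sakai.
\end{abstract}

\section{Introduction}

The one-phase Muskat problem \cite{muskat} describes a liquid that moves under gravity through a porous medium, next to a dry region. We take the flow periodic in the horizontal variables, so the liquid fills an open subset $\Omega(t)$ of $X=\T^{n-1}\times\R$. In units where all physical constants equal one, Darcy's law for the velocity $v$ and the pressure $p$ reads
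\begin{equation}\label{darcy}
v=-\nabla p-e_n,\quad \nabla\cdot v=0\quad\text{in }\Omega(t),\qquad p=0\quad\text{on }\partial\Omega(t).
\end{equation}
The interface $\partial\Omega(t)$ moves with the fluid, and $v\to0$ as $x_n\to-\infty$.

An interface can touch itself at a point, which is called a splash, or along a piece of hypersurface, which is called a splat. Water waves do both, in two and in three dimensions \cite{finite,3d}. For (\ref{darcy}) with $n=2$, splash singularities were constructed in \cite{splash}. They do not occur for two fluids of equal viscosity \cite{absence}, and graphs evolve globally \cite{dgn,ak}.

Splat singularities were excluded for $n=2$ by C\'ordoba and Pernas-Casta\~no \cite{nonsplat}; see \cite{inhom} for inhomogeneous media. They start from an $H^4$ curve with the arc-chord property, open up the contact with a conformal map, and propagate a strip of analyticity. The argument is two-dimensional. It concerns the first collision, and it uses that the curve is still smooth at that moment. Our purpose is to remove these three restrictions and to find the largest possible dimension of the set of self-intersections.

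To follow the flow through its singularities we use the Baiocchi--Duvaut transform, applied to Hele-Shaw flows in \cite{ej} and to (\ref{darcy}) by Alazard and Koch \cite{ak}. Let the initial domain $\Omega_0\subset X$ be open and connected, with
\begin{equation}\label{strip}
\{x_n<-b_0\}\subset\Omega_0\subset\{x_n<b_0\}\quad\text{for some }b_0.
\end{equation}
A \emph{weak solution} at time $t>0$ is a function $u\in C^1(X)$ which vanishes for large $x_n$ and satisfies
\begin{equation}\label{weak}
u\ge0,\qquad \Delta u=\chi_{\{u>0\}\setminus\Omega_0},\qquad \abs{\{u>0\}\setminus\Omega_0}=t\,\abs{\T^{n-1}}.
\end{equation}
The fluid domain is then $\Omega(t)=\{u>0\}-te_n$. The last condition expresses conservation of mass, and is equivalent to $\nabla u\to-te_n$ as $x_n\to-\infty$. Weak solutions exist for all times \cite{ak}, and classical solutions are weak solutions (Lemma \ref{classical}).

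We assume that each $x_0\in\partial\Omega_0$ is the vertex of a cone
\begin{equation}\label{cone}
\{x:\ \abs{x-x_0}<r,\ (x-x_0)\cdot e>\lambda\abs{x-x_0}\}\subset\Omega_0,\qquad \lambda<1/\sqrt n,
\end{equation}
where $r>0$, $\lambda$ and the unit vector $e$ may depend on $x_0$. Every $C^1$ domain qualifies. In the plane, so does every corner with fluid angle larger than $\pi/2$. Our main result is the following.

\begin{thm}\label{main}
Let $n\ge2$ and let $\Omega_0$ be a connected open set satisfying (\ref{strip}) and (\ref{cone}). For every $t>0$ there is a compact set $\Sigma(t)\subset\partial\Omega(t)$ with
\[
\dimH\Sigma(t)\le n-2
\]
such that, near each point of $\partial\Omega(t)\setminus\Sigma(t)$, the interface is a real-analytic hypersurface with the fluid on one side and the dry region on the other. If $n=2$, then $\Sigma(t)$ is finite.
\end{thm}

For parametrized interfaces this has the following consequence, in which no derivative is assumed to stay bounded at the time of breakdown.

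\begin{cor}\label{param}
Consider a classical solution on $[0,T)$, with $\Omega_0$ as above, whose interface is parametrized by embeddings $z(\cdot,t):M\to X$ of a compact manifold. Suppose that $z(\cdot,t)$ converges uniformly to a map $z(\cdot,T)$ as $t\to T$. Then every point whose preimage under $z(\cdot,T)$ is disconnected belongs to $\Sigma(T)$.
\end{cor}

When $z(\cdot,T)$ is an immersion, these are exactly the points of self-intersection. Thus there is no splat in any dimension. The bound $n-2$ is attained by the planar splash solutions of \cite{splash}, extended as constants in the other $n-2$ variables.

Away from $\overline{\Omega_0}$, a weak solution solves the obstacle problem
\begin{equation}\label{obst}
u\ge0,\qquad\Delta u=\chi_{\{u>0\}}.
\end{equation}
By \cite{caf77,caf98,kn}, the free boundary $\partial\{u>0\}$ splits into regular points and a closed set $\Sigma$ of singular points, where the contact set $\{u=0\}$ has density zero. Near a regular point the free boundary is a real-analytic hypersurface separating $\{u>0\}$ from the interior of $\{u=0\}$. The example $u=x_n^2/2$ shows that $\Sigma$ can have dimension $n-1$. We prove that this happens only in a rigid way.

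\begin{thm}\label{dicho}
Let $u$ solve (\ref{obst}) in an open set $D\subset\R^n$, $n\ge2$. Let $\cS\subset\Sigma$ be the set of points near which $\{u=0\}$ is a real-analytic hypersurface. Then $\cS$ is closed in $D$, and $\dimH(\Sigma\setminus\cS)\le n-2$.
\end{thm}

For $n=2$ this is contained in the classification of Sakai \cite{sakai91,sakai93}, which uses complex analysis; see \cite{fsv26} for a recent approach, also planar. The case $n=2$ of Theorem \ref{main} is a short deduction from Sakai's work, and the main contribution here is the case $n\ge3$. There, $\Sigma$ is locally contained in a $C^1$ hypersurface \cite{caf98}, finer expansions were found in \cite{fs}, and $\Sigma$ is small for almost every member of a monotone family \cite{frs}. The closest result, and one on which we rely, is that of Franceschini and Zato\'n \cite{fz}: outside a set of dimension at most $n-2$, singular points carry Taylor expansions of every order. We must decide what happens at such points. This is a unique continuation problem in which analyticity is essential, since Theorem \ref{dicho} fails for smooth right-hand sides \cite{schaeffer}. For a related problem, the branching of a Bernoulli free boundary on an analytic wall, the bound $n-2$ was obtained in \cite{fsv24} with a frequency function. Our method is different.

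The paper is organized as follows. Section \ref{esti} contains the basic estimate. In section \ref{decay} we use it to show that the contact set decays extremely fast at a point of infinite order, and in section \ref{propa} to propagate smallness. Section \ref{anal} combines the two and proves Theorem \ref{dicho}. Section \ref{nosplat} returns to the Muskat problem.

The idea is this. Up to an analytic function, $u$ is the Newtonian potential of its contact set $K$. On a hyperplane through the pole, all the iterated tangential Laplacians of the Newtonian kernel are positive. So, as in Pringsheim's theorem on power series with positive coefficients, the Taylor coefficients of $x'\mapsto\min_{x_n}u(x',x_n)$ should control the moments $\int_K\abs y^{2-n-2k}dy$. We show that this sign survives on a curved analytic surface, uniformly in $k$. The nonlinear errors are harmless as long as $k$ is at most a large multiple of $\log(1/\abs K)$. A choice of scale in the spirit of Borel's growth lemma then forces $K$ to have measure zero near the point.

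\section{Estimates on the Newtonian potential}\label{esti}

Until the end of section \ref{flatanal} we take $n\ge3$ and write $d=n-1$, $x=(x',x_n)$. Balls in $\R^n$, $\R^d$, $\C^n$, $\C^d$ are denoted by $B_r$, $B'_r$, $\B_r$, $\B'_r$, and $\omega$ is a unit vector of $\R^d$. Holomorphic functions on these balls are real at real points. The constants $C,c>0$ depend only on $n$, unless a subscript says otherwise. We set
\[
[G]_U=\sup_U\abs{D^2G-e_n\otimes e_n}.
\]

\subsection{Expansions and valleys}

Let $N(x)=c_n\abs x^{2-n}$ be the fundamental solution of $-\Delta$, and let $N_E=N*\chi_E$. We shall use the standard bounds
\begin{equation}\label{basic}
0\le N_E\le C\abs E^{2/n},\qquad\abs{\nabla N_E}\le C\abs E^{1/n}.
\end{equation}
For $z\in\C^n$ write $z^2=\sum z_i^2$. If $\abs z\le\abs y/4$, then $\abs{(z-y)^2-\abs y^2}\le\frac9{16}\abs y^2$. Hence $N(z-y)=\sum_{j\ge0}Z_j(z,y)$, where $Z_j$ is a homogeneous polynomial of degree $j$ in $z$ and
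\begin{equation}\label{Z1}
\abs{Z_j(z,y)}\le C4^j\abs z^j\abs y^{2-n-j}\qquad(z\in\C^n).
\end{equation}
For the same reason, Poisson's formula extends a harmonic function $w$ on $B_r$ holomorphically to $\B_{r/5}$, with
\begin{equation}\label{poisson}
\abs w+r^2\abs{D^2w}\le C\norm w_{L^\infty(B_r)}\quad\text{on }\B_{r/5}.
\end{equation}

Near complexified real lines the factor $4^j$ can be removed. Let $0<\xi\le1/4$, and let $\tau,\zeta\in\C$ satisfy $\abs\tau\le(1-\xi)\abs y$ and $\abs\zeta\le\xi^2\abs y/6$. The polynomial $\tau\mapsto(\tau\omega-y)^2$ is monic with two roots of modulus $\abs y$. Therefore
\[
\abs{(\tau\omega+\zeta e_n-y)^2}\ge\xi^2\abs y^2-2\abs\zeta\abs y-\abs\zeta^2\ge\tfrac12\xi^2\abs y^2,
\]
and Cauchy's inequality gives
\begin{equation}\label{Z2}
\abs{Z_j(\tau\omega+\zeta e_n,y)}\le C_\xi\abs y^{2-n-j}\qquad\text{for }\abs\tau\le1-\xi,\ \abs\zeta\le\xi^2/6.
\end{equation}

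We call a bounded measurable set $E\subset\R^n$ \emph{thin} if all the moments
\[
m_j=\int_E\abs y^{-n-j}dy,\qquad j\ge0,
\]
are finite. Then $\abs{E\cap B_r}\le m_jr^{n+j}$. Put $V_j(z)=\int_EZ_j(z,y)dy$. Splitting the integral at $\abs y=8\abs x$ and using (\ref{basic}) and (\ref{Z1}), we get for real $x$ and $J\ge2$
\begin{equation}\label{taylor}
\Big|N_E(x)-\sum_{j=0}^JV_j(x)\Big|\le C8^Jm_{J-2}\abs x^J+C\abs{E\cap B_{8\abs x}}^{2/n}.
\end{equation}
In particular, $\sum V_j$ is an asymptotic expansion of $N_E$ at the origin. Splitting at $\abs y=2\abs x$ gives, when $m_0\le1$,
\begin{equation}\label{grad}
\abs{\nabla N_E(x)-\nabla N_E(0)}\le Cm_0\abs x+C\abs{E\cap B_{2\abs x}}^{1/n}\le Cm_0^{1/n}\abs x.
\end{equation}

\begin{lem}\label{valley}
Let $G(w,\zeta)$ be holomorphic for $w$ in an open set and $\abs\zeta<s$. Suppose that $\abs{\partial_\zeta^2G-1}\le1/2$ and $\abs{\partial_\zeta G(w,0)}\le s/4$. Then $\partial_\zeta G(w,\cdot)$ has exactly one zero $g(w)$. It is holomorphic in $w$, and $\abs{\zeta-g(w)}\le2\abs{\partial_\zeta G(w,\zeta)}$ for $\abs\zeta<s$.
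\end{lem}

\begin{proof}
The map $\zeta\mapsto\zeta-\partial_\zeta G(w,\zeta)$ is $\frac12$-Lipschitz and preserves the disc $\abs\zeta\le s/2$.
\end{proof}

In particular, let $G$ be holomorphic in $\B_r$, with $[G]_{\B_r}\le\eta\le1/4$ and $\partial_nG(0)=0$. The lemma, with $s=r/2$, gives a holomorphic function $g$ on $\B'_{r/2}$ such that
\[
\partial_nG(z',g(z'))=0,\qquad g(0)=0,\qquad\abs{\nabla g}\le2\eta.
\]
We call $g$ the \emph{valley} of $G$, and $G(z',g(z'))$ its \emph{valley function}. At real points the valley function equals $\min_{\abs{x_n}\le\abs{x'}}G(x',x_n)$.

For $\phi$ analytic near $0\in\R^d$, let $\Lk\phi$ be the mean over $\omega\in S^{d-1}$ of the coefficient of $\tau^{2k}$ in $\phi(\tau\omega)$. By Pizzetti's formula,
\begin{equation}\label{pizzetti}
\Lk\phi=\frac{\Delta^k\phi(0)}{\prod_{j=0}^{k-1}(2j+2)(2j+d)}.
\end{equation}
If each function $\tau\mapsto\phi(\tau\omega)$ is holomorphic and bounded by $a$ for $\abs\tau<r$, then $\abs{\Lk\phi}\le ar^{-2k}$.

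\subsection{The sign of the kernel on a curved surface}

In this subsection $\Delta$ acts on $w\in\R^d\setminus\{0\}$. For a homogeneous polynomial $G$ we write $\norm G=\sup_{S^{d-1}}\abs G$. If $Y$ is a spherical harmonic of degree $l$, then
\[
\Delta(\abs w^aY)=(a-l)(a+l+d-2)\abs w^{a-2}Y.
\]
So, for every integer $q$,
\begin{equation}\label{iter}
\Delta^k(\abs w^{1-d+q}Y)=\prod_{j=0}^{k-1}(2j+d-1+l-q)(2j+1-l-q)\ \abs w^{1-d+q-2k}Y.
\end{equation}
Taking $l=q=0$ shows that $\Delta^k\abs w^{1-d}>0$.

\begin{lem}\label{alg}
There is $A=A(n)\ge1$ such that, for all $k,m\ge1$ and every homogeneous polynomial $G$ of degree $b\ge0$,
\[
\big|\Delta^k\big(G\abs w^{1-d-2m}\big)\big|\le A^{b+2m}\,k^{(2m-b)_+}\norm G\,\abs w^{b-2m}\,\Delta^k\abs w^{1-d}.
\]
\end{lem}

\begin{proof}
For $a\in\{\frac12,\frac{d-1}2\}$ and an integer $\alpha$, let
\[
\pi_a(\alpha)=\prod_{j=0}^{k-1}\frac{j+a+\alpha}{j+a}.
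\]
We claim that, for every integer $S\ge\max(1,\abs\alpha)$,
\begin{equation}\label{pi}
\abs{\pi_a(\alpha)}\le C^S(1+k/S)^\alpha.
\end{equation}
If $k\le2S$, then $\abs{\pi_a(\alpha)}\le\pi_a(S)\le2^k\binom{k+S}k\le2^{5S}$, while $(1+k/S)^\alpha\ge3^{-S}$. If $k>2S$, the product telescopes. For $\alpha\ge0$ we get
\[
\pi_a(\alpha)=\prod_{i=0}^{\alpha-1}\frac{k+a+i}{a+i}\le\frac{(Ck)^\alpha}{\alpha!}\le C^\alpha e^S\Big(\frac kS\Big)^\alpha,
\]
and for $\alpha<0$ we get
\[
\abs{\pi_a(\alpha)}=\prod_{i=1}^{\abs\alpha}\frac{\abs{a-i}}{k+a-i}\le\Big(\frac{CS}k\Big)^{\abs\alpha}.
\]
This proves (\ref{pi}).

Now write $G=\abs w^b\sum_lY_l$, where $Y_l$ is a spherical harmonic of degree $l\le b$ and $l\equiv b$ modulo $2$. The dimensions of the corresponding spaces add up to at most $d^b$, so $\sum_l\sup\abs{Y_l}\le d^b\norm G$. Let $q=b-2m$. By (\ref{iter}),
\[
\frac{\Delta^k(\abs w^{1-d+q}Y_l)}{\Delta^k\abs w^{1-d}}=\pi_{\frac{d-1}2}\Big(\frac{l-q}2\Big)\,\pi_{\frac12}\Big(-\frac{l+q}2\Big)\,\abs w^qY_l.
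\]
The two arguments are integers of modulus at most $S=b+2m$, and their sum is $-q$. By (\ref{pi}), the product of the two factors $\pi$ is at most $C^S(1+k/S)^{-q}\le C^S(2k)^{(2m-b)_+}$ in modulus. Summing over $l$ finishes the proof.
\end{proof}

\begin{lem}\label{sign}
There are $R_0\ge3$ and $\eta_0>0$, depending only on $n$, with the following property. Let $g$ be holomorphic in $\B'_{R_0}$ with $\abs{\nabla g}\le\eta_0$, and let $\Gamma(x')=(x',g(x'))$. If $k\ge1$, $y\in B_1$, $y'\ne0$ and $k\abs{y_n-g(y')}\le\eta_0\abs{y'}$, then
\[
\Lk\,\abs{\Gamma(\cdot)-y}^{2-n}\ge\frac1{8k}\abs{y'}^{2-n-2k}.
\]
\end{lem}

\begin{proof}
Take $R_0=2A+1$ and put $w=x'-y'$. Expand $g(x')-y_n=\sum_{b\ge0}G_b(w)$ in homogeneous polynomials. Then $G_0=g(y')-y_n$. By Cauchy's inequality, $\abs{G_b(w)}\le\eta_0(2A)^{1-b}\abs w^b$ for $b\ge1$ and $w\in\C^d$. The binomial series gives
\[
\abs{\Gamma(x')-y}^{2-n}=\abs w^{1-d}+\sum_{m\ge1}\binom{\frac{1-d}2}m\sum_{b_1,\dots,b_{2m}\ge0}G_{b_1}\cdots G_{b_{2m}}\abs w^{1-d-2m}.
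\]
For small $\eta_0$ the series converges absolutely and uniformly in a complex neighbourhood of $w=-y'$. We may therefore apply $\Delta^k$ term by term at that point.

Observe that $(2m-\sum b_i)_+$ is at most the number of indices $i$ with $b_i=0$. By Lemma \ref{alg}, the inner sum contributes at most $\theta^{2m}\Delta^k\abs w^{1-d}$ in modulus, where
\[
\theta=\frac{Ak\abs{G_0}}{\abs{y'}}+\sum_{b\ge1}A^{b+1}\norm{G_b}\abs{y'}^{b-1}\le3A^2\eta_0.
\]
The total relative error is at most $(1-\theta^2)^{(1-d)/2}-1$, which is less than $1/2$ for small $\eta_0$. Finally, by (\ref{pizzetti}) and (\ref{iter}),
\[
\frac{\Lk\abs{\cdot-y'}^{1-d}}{\abs{y'}^{1-d-2k}}=\prod_{j=0}^{k-1}\frac{(2j+d-1)(2j+1)}{(2j+d)(2j+2)}\ge\prod_{j=0}^{k-1}\Big(\frac{2j+1}{2j+2}\Big)^2\ge\frac1{4k}.\qedhere
\]
\end{proof}

\subsection{Estimates for the moments}

We fix $R=2R_0$. It will be important that neither $R$ nor the constant $20$ below depends on $\eps$.

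\begin{prop}\label{moments}
For every $\eps\in(0,1)$ there are $\eta>0$ and $k_0\ge2$, depending only on $n$ and $\eps$, such that the following holds for $k\ge k_0$. Let $h$ be holomorphic in $\B_R$ with $[h]_{\B_R}\le\eta$. Let $E$ be thin, and suppose that $W=h+N_E$ satisfies
\[
\partial_nW(0)=0,\qquad m_0\le e^{-\eps k},\qquad\abs{\partial_nW(y)}\le e^{-\eps k}\abs y\quad\text{for }y\in E\cap B_1.
\]
Let $\phi$ be the valley function of $h+\sum_{j=0}^{2k}V_j$ near the origin. Then
\begin{equation}\label{jet}
\phi(x')=\min_{\abs{x_n}\le\abs{x'}}W(x',x_n)+O(\abs{x'}^{2k+1})\quad\text{as }x'\to0,
\end{equation}
and
\begin{equation}\label{momest}
m_{2k-2}\le20^{2k}\,(1+\abs{\Lk\phi}).
\end{equation}
\end{prop}

\begin{proof}
Write $H=h+V_0+V_1$ and $P=\sum_{j=2}^{2k}V_j$. Then $[H]_{\B_R}\le\eta$, $\partial_nH(0)=0$ and $\abs{D^2P(0)}\le Cm_0$. So $\phi$ is well defined near $0$, and (\ref{jet}) follows from $W=H+P+O(\abs x^{2k+1})$. Subtracting an affine function of $x'$ from $h$, we may assume that $H(0)=0$ and $\nabla H(0)=0$. Let $g$ be the valley of $H$, defined on $\B'_{R_0}$, and let $\Gamma(z')=(z',g(z'))$. We decompose
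\begin{equation}\label{dec}
\phi=H\circ\Gamma+P\circ\Gamma+Q.
\end{equation}
Since $\abs{H\circ\Gamma}\le C$ on $\B'_1$, we have $\abs{\Lk(H\circ\Gamma)}\le C$.

\smallskip
\emph{Step 1: $E\cap B_1$ is close to the valley.} Let $y\in E\cap B_1$, $y\neq0$. We have
\[
\partial_nH(y)=\partial_nW(y)-\big(\partial_nN_E(y)-\partial_nN_E(0)\big).
\]
Lemma \ref{valley} and (\ref{grad}) give $\abs{y_n-g(y')}\le Ce^{-\eps k/n}\abs y$. Since $\abs{g(y')}\le2\eta\abs{y'}$, it follows for small $\eta$ and large $k$ that $\abs y\le2\abs{y'}$, and that Lemma \ref{sign} applies to $y$.

\smallskip
\emph{Step 2: the linear term.} We have $\Lk(P\circ\Gamma)=\int_EF(y)dy$, where
\[
F(y)=\Lk\sum_{j=2}^{2k}Z_j(\Gamma(\cdot),y).
\]
As $\Gamma(0)=0$, the terms $Z_j(\Gamma(\cdot),y)$ with $j=0$ or $j>2k$ are annihilated by $\Lk$. For $y\in E\cap B_1$, Step 1 and (\ref{Z1}) thus give
\[
F(y)=\Lk N(\Gamma(\cdot)-y)-\Lk Z_1(\Gamma(\cdot),y)\ge\frac ck\abs y^{2-n-2k}-C\abs y^{-n}.
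\]
For $\abs y\ge1$ we use that $\abs\Gamma\le1/8$ on $\B'_{1/16}$. There the sum is bounded by $C\abs y^{-n}$, by (\ref{Z1}), and so $\abs{F(y)}\le C16^{2k}\abs y^{-n}$. Integrating, and using $m_0\le1$,
\begin{equation}\label{linear}
\Lk(P\circ\Gamma)\ge\frac ck\,m_{2k-2}-C16^{2k}.
\end{equation}

\smallskip
\emph{Step 3: the nonlinear term.} If $m_{2k-2}\le m_0$, then (\ref{momest}) is trivial. Otherwise define $\rho\in(0,1)$ by $m_{2k-2}=m_0\rho^{2-2k}$. H\"older's inequality gives $m_j\le m_0\rho^{-j}$ for $0\le j\le2k-2$. Let $\xi=\eps/16$ and fix $\omega$. By (\ref{Z2}) and homogeneity,
\[
\abs{P(\tau\omega,\zeta)}\le C_\eps\sum_{j=2}^{2k}(1-\xi)^j\rho^jm_{j-2}\le C_\eps m_0\rho^2
\]
for $\abs\tau\le(1-\xi)^2\rho$ and $\abs\zeta\le(1-\xi)\xi^2\rho/6$. For these $\tau$, and for $\abs\zeta<s:=\xi^2\rho/10$, it follows that
\[
\abs{\partial_nP}\le C_\eps m_0\rho,\qquad\abs{\partial_n^2P}\le C_\eps m_0.
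\]

Choose $\eta$ and $k_0$ so that $\eta+C_\eps m_0\le\xi^2/40$. Then Lemma \ref{valley} applies to $(H+P)(\tau\omega,\zeta)$ on this set. It gives a holomorphic function $\tilde g(\tau)$, and $(H+P)(\tau\omega,\tilde g(\tau))$ continues $\phi(\tau\omega)$. Writing $g=g(\tau\omega)$, we have $\abs g\le2\eta\rho<s$ and
\[
\abs{\tilde g-g}\le2\abs{\partial_nP(\tau\omega,g)}\le C_\eps m_0\rho.
\]
Since $\partial_nH(\tau\omega,g)=0$, we conclude that
\[
\abs{Q(\tau\omega)}\le\abs{H(\tau\omega,\tilde g)-H(\tau\omega,g)}+\abs{P(\tau\omega,\tilde g)-P(\tau\omega,g)}\le C_\eps m_0^2\rho^2
\]
for $\abs\tau<(1-\xi)^2\rho$. As $(1-\xi)^{-4}\le e^{\eps/2}$, Cauchy's inequality yields
\[
\abs{\Lk Q}\le C_\eps m_0^2\rho^{2-2k}(1-\xi)^{-4k}\le C_\eps e^{-\eps k/2}\,m_{2k-2}.
\]
For large $k$ this is at most half of the first term on the right of (\ref{linear}). Applying $\Lk$ to (\ref{dec}), we find $m_{2k-2}\le Ck(16^{2k}+\abs{\Lk\phi})$, and (\ref{momest}) follows.
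\end{proof}

\section{Decay estimates at a flat point}\label{decay}

Let $u$ solve (\ref{obst}). We say that a point is \emph{flat} if, after a rigid motion which takes it to the origin, $u(x)=x_n^2/2+o(\abs x^2)$ and, for every $j$,
\begin{equation}\label{flat}
\abs{\{u=0\}\cap B_r}=O(r^j),\qquad\min_{\abs{x_n}\le\abs{x'}}u(x',x_n)=O(\abs{x'}^j).
\end{equation}

In this section and the next, $u$ is a solution in $B_{16}$ and $K=\{u=0\}\cap B_{16}$. Thus $\Delta u=1-\chi_K$, and $\nabla u=0$ on $K$. For $a\in B'_1$ and $0<r\le1$ we define
\[
K(a,r)=\{y\in K:\abs{y'-a}<r\},\qquad f(x')=\min_{\abs{x_n}\le1}u(x',x_n),
\]
\[
\delta(a,r)=\abs{K(a,r)}+\sup_{B'_r(a)}f,\qquad\delta(r)=\delta(0,r).
\]
The quantity $\delta$ measures how far the contact set is from being a hypersurface.

\begin{prop}\label{fast}
Suppose that the origin is flat, in the given coordinates, and that $K\subset\{\abs{y_n}\le\abs{y'}\}$. Then for every $\gamma>0$ we have $\delta(r)\le\exp(-r^{-\gamma})$ for all sufficiently small $r$.
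\end{prop}

\begin{proof}
We may assume that $\delta(r)>0$ for all $r$. Let $\psi(r)=\log(1/\delta(r))$, which is nonincreasing and tends to infinity as $r\to0$. Fix $\eps\in(0,1/4)$. For small $r$ put
\[
\ell=\frac r{5R},\qquad W(x)=\ell^{-2}u(\ell x),\qquad E=\ell^{-1}K(0,r),\qquad h=W-N_E,
\]
and let $k=\lfloor\psi(r)/(3\eps)\rfloor$.

We check the hypotheses of Proposition \ref{moments}. The set $E$ is thin by (\ref{flat}). The function $h-x_n^2/2$ is harmonic in $B_{5R}$, and it tends to zero uniformly as $r\to0$. By (\ref{poisson}), $[h]_{\B_R}\to0$. The gradient of $W$ vanishes on $E$, which contains the origin. Finally, for small $r$,
\[
m_0=\int_{K(0,r)}\abs y^{-n}dy\le\delta(r)^{1/2}\Big(\int_K\abs y^{-2n}dy\Big)^{1/2}\le\delta(r)^{1/3}\le e^{-\eps k}.
\]
By (\ref{jet}) and (\ref{flat}), $\phi(x')=O(\abs{x'}^{2k+1})$. Hence $\Lk\phi=0$ and $m_{2k-2}\le20^{2k}$. In particular,
\begin{equation}\label{mass}
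\abs{E\cap B_s}\le(20s)^{2k}\qquad(s\le1).
\end{equation}

It remains to bound $f$. By H\"older's inequality, $m_j\le400^j$ for $0\le j\le2k-2$. So $\abs{V_j(z)}\le C(1600\abs z)^j$ for $3\le j\le2k$, while $\abs{V_2(z)}\le Cm_0\abs z^2$. Let $G=h+\sum_{j=0}^{2k}V_j$, which vanishes at the origin together with its gradient. There is $s_0=s_0(n)\le1$ such that $[G]_{\B_{s_0}}\le1/4$ for small $r$. Then $\phi$ is holomorphic and bounded by $1$ on $\B'_{s_0/2}$, and the Schwarz lemma gives
\[
\abs{\phi(x')}\le(2\abs{x'}/s_0)^{2k}.
\]
By (\ref{taylor}) and (\ref{mass}), for $s\le1/16$ we have on $B_{2s}$
\[
\abs{W-G}\le C(320s)^{2k}+C(320s)^{4k/n}.
\]
Consequently there is $s_1=s_1(n)>0$ such that
\[
\abs{E\cap B_{2s_1}}\le e^{-k},\qquad\min_{\abs{x_n}\le\abs{x'}}W(x',x_n)\le e^{-k}\quad\text{for }\abs{x'}\le s_1.
\]
Since $K(0,s)\subset B_{2s}$ and $\ell\le1$, this gives $\delta(s_1\ell)\le2e^{-k}$. With $\theta=s_1/(5R)$, we have shown that
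\[
\psi(\theta r)\ge\frac{\psi(r)}{4\eps}\quad\text{for all sufficiently small }r.
\]
Here $\theta$ does not depend on $\eps$, and $\eps$ is arbitrarily small. Iteration proves the proposition.
\end{proof}

\section{The propagation of smallness}\label{propa}

We say that $u$ is \emph{$\eta$-normalized} if $\abs{u-x_n^2/2}+N_K\le\eta$ in $B_{16}$. The next result carries the smallness of $\delta$ from a ball to a larger one. The exponent drops by a fixed factor, but the assumption at the outer scale $L\ell$ can be as weak as we please in comparison.

\begin{prop}\label{three}
There are an integer $L$ and numbers $\Theta_1>1>\beta_1>0$, depending only on $n$, with the following property. For every $\eps\in(0,1)$ there are $\eta_1>0$ and $k_1$ such that, if $u$ is $\eta_1$-normalized, $a\in B_1'$, $k\ge k_1$ is an integer, $e^{-k}\le\ell\le1/L$, and
\begin{gather}
\delta(a,\ell)\le e^{-\Theta_1k},\label{h1}\\
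\abs{K(a,L\ell)}\le e^{-\eps k}\ell^n,\label{h2}\\
\int_{K\setminus K(a,L\ell)}\abs{y'-a}^{-n}dy\le\eta_1,\label{h3}
\end{gather}
then $\delta(a,4\ell)\le e^{-\beta_1k}$.
\end{prop}

\begin{proof}
Let $\Lambda=10^4$ and $L=\lceil4R\Lambda\rceil$. Throughout, $\eta_1$ is small and $k_1$ is large in terms of $n$ and $\eps$.

\smallskip
\emph{Step 1: analytic approximations.} For $\ell\le r\le L\ell$ let
\[
h_r=u-N_{K(a,r)}=(u-N_K)+N_{K\setminus K(a,r)},
\]
and consider the convex set
\[
T_r=\{z\in\C^n:\ \abs{\re z'-a}<r/2,\ \abs{\re z_n}<3/2,\ \abs{\im z}<r/4\}\subset\B_3.
\]
The function $u-N_K-x_n^2/2$ is harmonic in $B_{16}$ and bounded by $\eta_1$, so (\ref{poisson}) applies to it. If $z\in T_r$ and $y\in K\setminus K(a,r)$, then
\[
\abs{\re z-y}\ge\tfrac12\abs{y'-a}\ge2\abs{\im z}.
\]
Hence $\abs{N(z-y)}\le CN(\re z-y)$ and $\abs{D^2N(z-y)}\le C\abs{y'-a}^{-n}$. By (\ref{h2}) and (\ref{h3}), $h_r$ is holomorphic in $T_r$, with
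\begin{equation}\label{hr}
\abs{h_r}\le C,\qquad[h_r]_{T_r}\le C\eta_1.
\end{equation}

For $\abs{x'-a}<r/2$, the function $h_r(x',\cdot)$ is strictly convex on $[-1,1]$ and within $\eta_1$ of $x_n^2/2$. So it attains its minimum $f_r(x')$ at a single point, which lies in $(-1/2,1/2)$. By (\ref{basic}),
\begin{equation}\label{ffr}
\abs{f-f_r}\le C\abs{K(a,r)}^{2/n}.
\end{equation}
Let $x^r\in\R^n$ be the minimum point above $a$. Then $\B_{r/4}(x^r)\subset T_r$, and $f_r$ is the valley function of $h_r$ centred at $x^r$. It thus extends holomorphically to $\B'_{r/8}(a)$, where it is bounded by $C$.

Now let $r\le64\ell$. For real $\abs\tau\le\ell/16$, (\ref{ffr}) bounds $\abs{f_r(a+\tau\omega)}$ by $C(\delta(a,\ell)+\abs{K(a,r)})^{2/n}$. The two-constants theorem in the disc $\abs\tau<r/8$, slit along this segment, gives $\beta=\beta(n)\in(0,2/n)$ such that
\begin{equation}\label{twoc}
\abs{f_r(a+\tau\omega)}\le C\big(\delta(a,\ell)+\abs{K(a,r)}\big)^\beta\qquad(\tau\in\C,\ \abs\tau\le r/16).
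\end{equation}

\smallskip
\emph{Step 2: the moments.} Put $\lambda=\Lambda\ell\le1$ and $\bar x=x^\ell$, and define
\[
W(x)=\lambda^{-2}h_\ell(\bar x+\lambda x),\qquad h(x)=\lambda^{-2}h_{L\ell}(\bar x+\lambda x),
\]
\[
E=\lambda^{-1}\big((K(a,L\ell)\setminus K(a,\ell))-\bar x\big).
\]
Then $W=h+N_E$ and $\partial_nW(0)=0$. By (\ref{hr}), $[h]_{\B_R}\le C\eta_1$. The set $E$ lies in $\{\abs{y'}\ge1/\Lambda\}$, so it is thin, and $m_0\le e^{-\eps k}$ by (\ref{h2}). Since $\nabla u=0$ on $K$, for $y\in E$ we have
\[
\abs{\partial_nW(y)}=\lambda^{-1}\abs{\partial_nN_{K(a,\ell)}(\bar x+\lambda y)}\le C\ell^{-1}e^{-\Theta_1k/n}\abs y\le e^{-k}\abs y,
\]
provided that $\Theta_1\ge3n$. So Proposition \ref{moments} applies.

By (\ref{jet}), $\phi(x')=\lambda^{-2}f_\ell(a+\lambda x')+O(\abs{x'}^{2k+1})$. Using (\ref{twoc}) with $r=\ell$, we get
\[
\abs{\Lk\phi}\le Ce^{2k}(16\Lambda)^{2k}e^{-\beta\Theta_1k}\le1,
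\]
once $\Theta_1$ is fixed large enough in terms of $n$. Therefore $m_{2k-2}\le2\cdot20^{2k}$.

\smallskip
\emph{Step 3: conclusion.} Let $y\in K(a,64\ell)$. Both $y$ and $\bar x$ lie in $T_{L\ell}$, and $\partial_nu(y)=\partial_nh_\ell(\bar x)=0$. By (\ref{basic}) and (\ref{h2}), $\abs{\partial_nh_{L\ell}}\le Ce^{-\eps k/n}\ell$ at both points. Together with (\ref{hr}) this gives
\[
\abs{y_n-\bar x_n}\le\tfrac14\abs{y-\bar x}+\ell,
\]
and hence $\abs{y-\bar x}<128\ell$. It follows that
\[
\abs{K(a,64\ell)}\le\delta(a,\ell)+\abs{E\cap B_{128/\Lambda}}\le e^{-\Theta_1k}+2\Big(\frac{20\cdot128}\Lambda\Big)^{2k}\le e^{-k}.
\]
Finally, (\ref{ffr}) and (\ref{twoc}) with $r=64\ell$ give $f\le Ce^{-\beta k}$ on $B'_{4\ell}(a)$. The proposition follows with $\beta_1=\beta/2$.
\end{proof}

\section{Analyticity at singular points}\label{anal}

\subsection{Flat points}\label{flatanal}

\begin{thm}\label{uc}
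Let $u$ solve (\ref{obst}), with $n\ge3$. Near a flat point, $u$ is real-analytic and $\{u=0\}$ is a real-analytic hypersurface.
\end{thm}

\begin{proof}
With the constants of Proposition \ref{three}, set
\[
\Theta=3\Theta_1/\beta_1,\qquad\eps=\beta_1\Theta^{-L}/6,
\]
and let $\eta_1$, $k_1$ correspond to this $\eps$. Place the flat point at the origin and replace $u$ by $r^{-2}u(r\,\cdot)$ with $r$ small. The origin is still flat. Moreover $u$ is now $\eta_1$-normalized, and
\begin{equation}\label{norm}
K\subset\{\abs{y_n}\le\abs{y'}\},\qquad\int_K\abs{y'}^{-n}dy\le\eta_1/2.
\end{equation}

It suffices to show that $\delta(\rho)=0$ for some $\rho>0$. Indeed, in that case $\Delta u=1$ near the origin, so $u$ is analytic there. Since $\partial_n^2u(0)=1$, the set $\{\partial_nu=0\}$ is locally an analytic graph, which contains $K$. As $f=0$ on $B'_\rho$, (\ref{norm}) shows that $K$ is locally the whole graph.

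Suppose then that $\delta(\rho)>0$ for all $\rho$. The function $\delta$ is nondecreasing and left-continuous. For $i\ge0$ let
\[
\rho_i=\max\{\rho\le1/2:\ \delta(\rho)\le e^{-\Theta^i}\}.
\]
These radii are positive and decrease to $0$. By Proposition \ref{fast}, $i^{-1}\log\rho_i\to0$. In particular $\rho_i\ge c_12^{-i}$ for some $c_1>0$ which depends on $u$.

\smallskip
\emph{Step 1: the choice of scale.} For $\sigma>0$, the sequence
\[
\log\rho_i+\sigma i-2^{-i}
\]
tends to $+\infty$, so it attains its minimum at some index $j=j(\sigma)$. Since $\rho_i\to0$, we have $j\to\infty$ as $\sigma\to0$. Define
\[
\ell=(\sigma+2^{-j})\rho_j,\qquad\text{so that}\qquad\ell\ge c_14^{-j}.
\]
By minimality, $\log(\rho_i/\rho_j)\ge\sigma(j-i)+2^{-i}-2^{-j}$ for all $i$. For $i=j+1$ this gives
\begin{equation}\label{s1}
\rho_{j+1}\ge\rho_j-\ell.
\end{equation}
For $i<j$, the difference $2^{-i}-2^{-j}$ is at least $(j-i)2^{-j}$ and also at least $2^{-i-1}$. Hence
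\begin{equation}\label{s2}
\rho_i\ge\rho_j+(j-i)\ell,\qquad\rho_i-\rho_j\ge2^{-i-2}\rho_i\ge c_14^{-i-1}\qquad(i<j).
\end{equation}

\smallskip
\emph{Step 2: the hypotheses of Proposition \ref{three}.} Let $k=\lceil2\Theta^j/\beta_1\rceil$. Then
\[
\Theta_1k\le\Theta^{j+1},\qquad\eps k\le\Theta^{j-L}/2.
\]
For small $\sigma$ we have $k\ge k_1$, $e^{-k}\le\ell\le\min(1/L,\rho_j/4)$ and $\rho_j+\ell\le1/2$. Consider any $a$ with $\abs a\le\rho_j-2\ell$.

By (\ref{s1}), $B'_\ell(a)\subset B'_{\rho_{j+1}}$, and (\ref{h1}) follows. By (\ref{s2}), $B'_{L\ell}(a)\subset B'_{\rho_{j-L}}$. So $\abs{K(a,L\ell)}\le e^{-\Theta^{j-L}}$, which implies (\ref{h2}) for small $\sigma$ because $\ell\ge c_14^{-j}$.

To check (\ref{h3}), fix an index $I$. We split $K$ according to whether $\abs{y'}\ge\rho_I$, or $\rho_{i+1}\le\abs{y'}<\rho_i$ with $I\le i\le j-2$, or $\abs{y'}<\rho_{j-1}$. Using (\ref{norm}) and (\ref{s2}), we obtain
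\[
\int_{K\setminus K(a,L\ell)}\frac{dy}{\abs{y'-a}^n}\le\Big(1-\frac{\rho_j}{\rho_I}\Big)^{-n}\frac{\eta_1}2+\sum_{i\ge I}\frac{e^{-\Theta^i}}{(c_14^{-i-2})^n}+\frac{e^{-\Theta^{j-1}}}{(c_14^{-j})^n}.
\]
Choose $I$ so that the sum is at most $\eta_1/4$. Then the right-hand side is at most $\eta_1$ for small $\sigma$, uniformly in $a$.

\smallskip
\emph{Step 3: the contradiction.} Proposition \ref{three} gives $\delta(a,4\ell)\le e^{-2\Theta^j}$ whenever $\abs a\le\rho_j-2\ell$. The ball $B'_{\rho_j+\ell}$ is covered by at most $C\ell^{-d}$ such balls $B'_{4\ell}(a)$. Hence, for small $\sigma$,
\[
\delta(\rho_j+\ell)\le C(c_14^{-j})^{-d}e^{-2\Theta^j}\le e^{-\Theta^j}.
\]
This contradicts the definition of $\rho_j$.
\end{proof}

\subsection{Proof of Theorem \ref{dicho}}

For $n=2$, Sakai's theorem \cite{sakai91,sakai93} says that a singular point either belongs to $\cS$ or is isolated in $\Sigma$. Both assertions follow from this. For $n\ge3$ we use the following result.

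\begin{thm}[{Franceschini--Zato\'n \cite[Theorem 1.1]{fz}}]\label{FZ}
Let $u$ solve (\ref{obst}) in a ball. There is a relatively closed set $\Sigma^\infty\subset\Sigma$ with $\dimH(\Sigma\setminus\Sigma^\infty)\le n-2$ and with the following property. For every $x\in\Sigma^\infty$ and $k\ge2$ there is a polynomial $P_{k,x}$ of degree at most $k$, with $\Delta P_{k,x}=1$, such that
\[
u(x+y)=P_{k,x}(y)+O(\abs y^{k+1}).
\]
The map $x\mapsto(P_{k,x})_k$ is smooth on $\Sigma^\infty$ in the sense of Whitney.
\end{thm}

Theorem \ref{dicho} is local, so we may take $D$ to be a ball. By Whitney's extension theorem there is $U\in C^\infty(D)$ whose Taylor polynomials at each $x\in\Sigma^\infty$ are the $P_{k,x}$. On $\Sigma^\infty$ we have $U=0$, $\nabla U=0$, $D^2U\ge0$ and $\Delta U=1$.

Fix $x_0\in\Sigma^\infty$ and a direction $e$ with $\partial_e^2U(x_0)>0$. In a neighbourhood of $x_0$, the set $\mathcal M=\{\partial_eU=0\}$ is a smooth hypersurface containing $\Sigma^\infty$. We work in this neighbourhood.

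We claim that if $x\in\Sigma^\infty$ and $U|_{\mathcal M}$ vanishes to infinite order at $x$, then $x$ is flat. Choose coordinates in which $x=0$ and $T_0\mathcal M=\{x_n=0\}$. Since $\nabla U(0)=0$, the form $D^2U(0)$ vanishes on $T_0\mathcal M$. It is nonnegative with trace one, so it equals $e_n\otimes e_n$. Thus $u=x_n^2/2+o(\abs x^2)$. Near $0$, $\mathcal M$ is a graph contained in $\{\abs{x_n}\le\abs{x'}\}$, and $u-U$ vanishes to infinite order at $0$. This gives the second condition in (\ref{flat}). For the first, we test the identity $\chi_{\{u=0\}}=\Delta(P_{k,0}-u)$ with a cut-off function and get
\[
\abs{\{u=0\}\cap B_r}\le Cr^{n-2}\sup_{B_{2r}}\abs{u-P_{k,0}}=O(r^{n+k-1}).
\]
The claim is proved. By Theorem \ref{uc}, every such point belongs to $\cS$.

Therefore $\Sigma^\infty\setminus\cS$ consists of zeros of finite order of the smooth function $U|_{\mathcal M}$. At such a zero, some derivative of $U|_{\mathcal M}$ vanishes and has nonzero gradient. These zeros thus lie in countably many submanifolds of dimension $n-2$. Together with Theorem \ref{FZ}, this gives $\dimH(\Sigma\setminus\cS)\le n-2$.

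Finally, let $x_0\in\overline\cS\cap D$. Since $\cS$ is a hypersurface and $\dimH(\cS\setminus\Sigma^\infty)\le n-2$, the closed set $\Sigma^\infty$ contains $\overline\cS\cap D$. Near $x_0$, the hypersurface $\cS$ is then contained in $\mathcal M$, so it is open in $\mathcal M$, and $U$ vanishes on it. By continuity, all the derivatives of $U|_{\mathcal M}$ vanish at $x_0$. The claim and Theorem \ref{uc} give $x_0\in\cS$. Hence $\cS$ is closed in $D$.\qed

\section{Non-splat singularity}\label{nosplat}

\subsection{The fluid domain}

The two lemmas of this subsection are known in essence; see \cite{ej,klv,ak}. We give the short proofs for our setting.

\begin{lem}\label{domain}
Under the hypotheses of Theorem \ref{main}, let $u$ be a weak solution at time $t>0$. Then $\{u>0\}$ is connected and contains $\overline{\Omega_0}$.
\end{lem}

\begin{proof}
The function $u$ is subharmonic in $X$. If it vanished identically in $\Omega_0$, it would have compact support and hence be zero, contrary to (\ref{weak}). Being harmonic and nonnegative in the connected set $\Omega_0$, it is therefore positive there. Any component of $\{u>0\}$ not containing $\Omega_0$ would be bounded, which the maximum principle forbids.

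Suppose that $u(x_0)=0$ for some $x_0\in\partial\Omega_0$. Since $u\ge0$ and $\abs{\Delta u}\le1$, Harnack's inequality gives $u(x)\le C\abs{x-x_0}^2$ near $x_0$. Take $x_0=0$, and with the notation of (\ref{cone}) choose $\lambda'$ with $\max(\lambda,0)<\lambda'<1/\sqrt n$.

The harmonic polynomial $n(x\cdot e)^2-\abs x^2$ is positive in the cone $\{x\cdot e>\abs x/\sqrt n\}$ and vanishes on its boundary. By strict monotonicity of the first Dirichlet eigenvalue of spherical caps, the wider cone $\{x\cdot e>\lambda'\abs x\}$ carries a positive harmonic function which vanishes on its boundary and is homogeneous of some degree $\alpha<2$. On the part of this cone in $B_{r/2}$, the maximum principle bounds $u$ from below by a positive multiple of that function. This contradicts the quadratic upper bound.
\end{proof}

By a \emph{classical solution} we mean one for which the embeddings $z$ are $C^1$ in all variables and $C^2$ in the parameter, and the pressure is continuous in $(x,t)$ and $C^1$ in $x$ up to the interface.

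\begin{lem}\label{classical}
In the setting of Corollary \ref{param}, extend $p$ by zero to the dry region and let
\[
u_t(x)=\int_0^tp(x-se_n,s)\,ds.
\]
For $0<t<T$, $u_t$ is a weak solution at time $t$, and $\{u_t>0\}=\Omega(t)+te_n$. As $t\to T$, $u_t$ increases and converges in $C^1_{\rm loc}$ to a weak solution $u_T$ at time $T$.
\end{lem}

\begin{proof}
Let $G(t)=\Omega(t)+te_n$ and $q(x,t)=p(x-te_n,t)$. The function $q$ is harmonic in the connected set $G(t)$, it vanishes on $\partial G(t)$, and $\nabla q\to-e_n$ as $x_n\to-\infty$. So $q>0$ in $G(t)$. By (\ref{darcy}), the outward normal velocity of $\partial G(t)$ is $-\partial_\nu q\ge0$. Hence $G(t)$ increases, and $\{u_t>0\}=G(t)$. For $\varphi\in C_c^\infty(X)$,
\[
\frac d{dt}\int_{G(t)}\varphi=-\int_{\partial G(t)}\varphi\,\partial_\nu q=\int_Xq\,\Delta\varphi.
\]
Integration in time gives $\Delta u_t=\chi_{G(t)\setminus\Omega_0}$. The total flux $-\int_{\partial G(t)}\partial_\nu q$ equals $\abs{\T^{n-1}}$, which gives the last condition in (\ref{weak}).

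Since $z(\cdot,t)$ converges uniformly, all the $u_t$ vanish above a common height. They are then locally uniformly bounded, by Harnack's inequality, and they converge in $C^1_{\rm loc}$ by elliptic estimates. The limit is positive exactly on $\bigcup_{t<T}G(t)$, so (\ref{weak}) passes to the limit.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Let $u$ be a weak solution at time $t$. By Lemma \ref{domain}, the free boundary $\partial\{u>0\}$ is a compact subset of $X\setminus\overline{\Omega_0}$, where $u$ solves (\ref{obst}). Let $\Sigma$ be its singular set, and define $\Sigma(t)=\Sigma-te_n$. This set is compact, and the other points of the interface are regular. In view of Theorem \ref{dicho}, it remains to show that $\cS$ is empty.

Suppose that $x\in\cS$. By Theorem \ref{dicho}, $\cS$ is a compact embedded hypersurface of $X$ without boundary. Take a short segment which crosses $\cS$ transversally at $x$ and otherwise lies in $\{u>0\}$. Since $\{u>0\}$ is connected, we can join its endpoints inside $\{u>0\}$. This produces a loop whose intersection number with $\cS$ is odd. But a large vertical translation moves the loop off $\cS$, and the intersection number modulo $2$ is invariant under homotopy. This is a contradiction.

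Thus $\cS=\emptyset$ and $\dimH\Sigma(t)\le n-2$. If $n=2$, every point of the compact set $\Sigma$ is isolated by Sakai's theorem, so $\Sigma(t)$ is finite.\qed

\subsection{Proof of Corollary \ref{param}}

We use the stability of regular points (\cite{caf98}, \cite[Chapter 4]{psu}). If $x$ is a regular point of a solution of (\ref{obst}), there is a small cylinder centred at $x$ in which the free boundary of every solution that is close enough in the uniform norm near $x$ is a Lipschitz graph over the base, with a fixed Lipschitz constant.

Let $u_t$ be as in Lemma \ref{classical}, and put $w(\alpha,t)=z(\alpha,t)+te_n$. For $t<T$, $w(\cdot,t)$ is a homeomorphism of $M$ onto $\partial\{u_t>0\}$. Since $u_t$ increases to $u_T$ locally uniformly, $w(\cdot,T)$ takes values in $\partial\{u_T>0\}$.

Let $x$ be a regular point of $u_T$, and suppose that the compact set $F=w(\cdot,T)^{-1}(x)$ is disconnected. Then there are $\alpha_1,\alpha_2\in F$ and an open set $O\subset M$ with
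\[
\alpha_1\in O,\qquad\alpha_2\notin\overline O,\qquad\partial O\cap F=\emptyset.
\]
By the stability property, for $t$ close to $T$ the points $w(\alpha_1,t)$ and $w(\alpha_2,t)$ are joined in $\partial\{u_t>0\}$ by an arc which shrinks to $x$ as $t\to T$. The preimage of this arc joins $\alpha_1$ to $\alpha_2$, so it contains a point $\alpha(t)\in\partial O$. Any limit point of $\alpha(t)$ as $t\to T$ lies in $\partial O\cap F$, a contradiction.\qed

\begin{nota}
Connectedness of $\Omega_0$ cannot be dropped: a horizontal slab of liquid falls freely and hits a flat pool below it along a whole hyperplane. Condition (\ref{cone}) serves only to ensure that $u>0$ on $\overline{\Omega_0}$, which can fail for a while at an acute corner \cite{klv,ak}. For any connected $\Omega_0$ satisfying (\ref{strip}), the conclusion of Theorem \ref{main} holds at each time at which $u>0$ on $\overline{\Omega_0}$. We do not treat the other times. Nor do we prove that $\Sigma(t)$ has finite $\mathcal H^{n-2}$ measure when $n\ge3$.
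\end{nota}

\end{document}
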